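# Separation of variables and the exact spectrum of the quantum elliptic Calogero–Moser system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the spectral problem of the elliptic Calogero–Moser system on a circle for every particle number $N$, every coupling $g>0$ and every real nome $p$. Each joint eigenfunction is an explicit integral transform of a product of solutions of one ordinary differential equation of order $N$. The joint spectrum is simple, and it is exactly the solution set of a periodic boundary value problem for a companion equation. For integer coupling and any rectangular period lattice, we prove that the Bethe ansatz, in Wronskian form, is complete.

## 1. Setting and results

### 1.1 The problem

Fix $N\ge2$, $g>0$ and $p\in(-1,1)$. If $p\neq0$, write $p=e^{2\pi\mathrm i\tau}$ and $\Lambda=\mathbb Z+\tau\mathbb Z$. Put
$$\theta(t)=\frac{\sin\pi t}{\pi}\prod_{n\ge1}\frac{1-2p^n\cos2\pi t+p^{2n}}{(1-p^n)^2},\qquad V=-(\log\theta)''=\wp+\text{const}.$$
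For tuples $x,y$ of any lengths, put
$$\langle x\rangle=\sum_i x_i,\qquad \Theta(x)=\prod_{i<j}\theta(x_i-x_j),\qquad C(x,y)=\frac{\Theta(x)\Theta(y)}{\prod_{i,j}\theta(x_i-y_j)}.$$
We also write $\Delta(x)=\prod_{i<j}(x_i-x_j)$ and $\rho_j=(N+1)/2-j$.

The integrals of motion $I_k$ are defined by
$$\sum_{k=0}^N z^{N-k}I_k=\sum_{M}\ \prod_{\{i,j\}\in M}g(g-1)V(x_i-x_j)\prod_{m\text{ unmatched}}(z+\partial_m),\tag{1}$$
where $M$ runs over the partial matchings of $\{1,\dots,N\}$. They commute [OS]. The Hamiltonian is
$$H=I_2-\tfrac12I_1^2=-\tfrac12\sum_i\partial_i^2+g(g-1)\sum_{i<j}V(x_i-x_j).$$

Write wave functions as $|\Theta|^gF$ and set $D_k=\Theta^{-g}I_k\Theta^g$. Let $\mathcal H$ be the space of symmetric functions in $L^2(\mathbb R^N/\mathbb Z^N,|\Theta|^{2g}dx)$, and let $\mathcal A\subset\mathcal H$ consist of the real-analytic ones.

For a monic complex polynomial $P(z)=\sum_k P_kz^{N-k}$, call $F$ a *$P$-solution* if $D_kF=P_kF$ for all $k$. Its energy is $P_2-P_1^2/2$. Let $\Sigma_p$ be the set of $P$ for which $\mathcal A$ contains a nonzero $P$-solution. The problem is to find $\Sigma_p$ and the eigenfunctions.

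### 1.2 Previous results

For $N=2$ this is the Lamé equation. For $p=0$ the eigenfunctions are Jack polynomials. Beyond these cases, the following was known.

* **Bethe ansatz.** For integer $g$, Felder and Varchenko [FV] built Bloch eigenfunctions from solutions of nested Bethe equations. Takemura [T] obtained square-integrable states from them for small $p$. His result covers all states for $N=2$ and for $(N,g)=(3,2)$, and in general depends on a nondegeneracy conjecture. Chalykh, Etingof and Oblomkov [CEO] constructed Bloch solutions for all root systems and obtained discrete states by symmetrizing them.
* **Series.** Komori and Takemura [KT] proved self-adjointness, and convergence of perturbation theory for small $p$. Langmann [L] found explicit series. Koroteev [K] gives formal eigenfunctions of the relativistic model at generic parameters and discusses the related one-point opers.
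* **Separation of variables.** Sklyanin [S] treated $N=3$. Mangazeev [Man] proposed a kernel for $N=4$, leaving the boundary conditions open. The case $p=0$ is solved in [KMS]. Grekov and Nekrasov [GN] wrote down the quantum spectral curve for all $N$ and solved it by gauge theory. They left open the problem of expressing eigenfunctions as integral transforms of products of its solutions.
* **Quantization.** Nekrasov and Shatashvili [NS] predicted exact quantization conditions from gauge theory. See [BGG] for $N=2$.

To my knowledge, the three theorems below are new for general $N$. None assumes that $p$ is small or that a parameter is generic.

### 1.3 New results

For $a\in\mathbb C$ define ordinary differential operators
$$M^a_ku(t)=\partial_s^k\big[\theta(t-as)\,u(t-s)\big]_{s=0},\qquad L_P^a=\sum_{k=0}^NP_{N-k}M_k^a.\tag{2}$$
For $a=g$ and $a=1-g$ these are, up to conventions, the two quantum curves of [GN]. The coefficients are entire, and
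$$(-1)^NL_P^a=\theta\,\partial^N+(Na\theta'-P_1\theta)\,\partial^{N-1}+\cdots.$$
So the zeros of $\theta$ are regular singular points, with exponents $0,1,\dots,N-2$ and $N-1-Na$.

Write $y\prec x$ if $x_1<y_1<x_2<\dots<y_{n-1}<x_n$. For a pattern $x^1\prec x^2\prec\dots\prec x^N=x$ with $x^k\in\mathbb R^k$, put $t_k=\langle x^k\rangle-\langle x^{k-1}\rangle$, where $x^0$ is empty. Let
$$\mathcal U=\{x\in\mathbb R^N:|x_i-x_j|<1\text{ for all }i,j\}.$$

**Theorem A (separation of variables).** *For every $P$ there is a unique symmetric real-analytic $P$-solution $F_P$ on $\mathcal U$ with $F_P(0)=1$. It depends analytically on $(P,p,g)$.*

1. *Let $u_1,\dots,u_N$ be a basis of solutions of $L_P^gu=0$ on $(0,1)$. For $0<x_1<\dots<x_N<1$, the function $|\Theta(x)|^gF_P(x)$ is a nonzero constant times*
$$\prod_{i=1}^N\theta(x_i)^{g-1}\int_{x^1\prec\cdots\prec x^N=x}\ \prod_{k=2}^N|C(x^k,x^{k-1})|^{1-g}\,\det\big[(M^g_{j-1}u_i)(t_i)\big]_{i,j=1}^N\,dx^1\cdots dx^{N-1}.\tag{3}$$
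2. *The function $f_P(t)=F_P(t,0,\dots,0)$ on $(-1,1)$ satisfies*
$$L_P^{1-g}\big(\theta^{Ng-1}f_P\big)=0,\qquad f_P(0)=1.\tag{4}$$

By the list of exponents, (4) determines the Taylor series of $f_P$ unless $Ng\in\{1,\dots,N-2\}$. In those cases $f_P$ is determined by continuity in $g$. Thus $f_P$ is computed from an ordinary differential equation alone.

**Theorem B (exact spectrum).**

1. *A polynomial $P$ lies in $\Sigma_p$ if and only if*
$$f_P^{(j)}(\tfrac12)=f_P^{(j)}(-\tfrac12),\qquad j=0,\dots,N-1.\tag{5}$$
*Its eigenspace is then $\mathbb CF_P$. These eigenfunctions form an orthogonal basis of $\mathcal H$.*
2. *Every complex solution $(P_1,\dots,P_N)$ of (5) has $\mathrm i^kP_k\in\mathbb R$, and the Jacobian of (5) is nonzero there.*
3. *The spectrum consists of pairwise disjoint real-analytic branches $P^\lambda(p)$, defined on all of $(-1,1)$. They are indexed by integers $\lambda_1\ge\dots\ge\lambda_N$, with $P^\lambda(0)=\prod_j(z+2\pi\mathrm i(\lambda_j+g\rho_j))$.*
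4. *For $p\ne0$ and $P\in\Sigma_p$, the monodromy of the equation $L_P^{1-g}(\theta^{g-1}\chi)=0$ along the cycle $t\mapsto t+1$ has eigenvalues $e^{2\pi\mathrm ig\rho_j}$.*

Part 4 is the exponentiated form of a quantization rule of the kind predicted in [NS], namely that the Floquet exponents equal $\lambda+g\rho$.

Now let $g=l+1$ with $l\in\mathbb Z_{>0}$, and let $\tau\in\mathrm i\mathbb R_{>0}$. A *Bethe solution* is a set of $N$ linearly independent functions
$$q_i(t)=c_i\,e^{2\pi\mathrm i\xi_it}\prod_{k=1}^l\theta(t-a_{ik}),\qquad \xi_i\in\mathbb Z+\tfrac{(N-1)g}{2},$$
such that
$$q_1(t)+\dots+q_N(t)=t^{Ng-1}+O(t^{Ng})\qquad(t\to0).\tag{6}$$
Define iterated residues by $R_1[G]=G$ and
$$R_n[G](x)=\operatorname*{Res}_{y_1=x_1}\cdots\operatorname*{Res}_{y_{n-1}=x_{n-1}}C(x,y)^{l+1}\,R_{n-1}\big[G(\,\cdot\,,\langle x\rangle-\langle y\rangle)\big](y).$$

**Theorem C (completeness of the Bethe ansatz).**

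1. *Each Bethe solution spans $\ker L_P^{-l}$ for a unique $P$. This gives a bijection from Bethe solutions onto $\Sigma_p$.*
2. *The multipliers $b_i$ of $q_i/\theta^l$ under $t\mapsto t+\tau$ are real and distinct.*
3. *The function*
$$\omega(x)=\prod_i\theta(x_i)^{-l-1}\,R_N\Big[\det\big[(M^{-l}_{j-1}q_i)(t_i)\big]\Big](x)\tag{7}$$
*is a nonzero joint eigenfunction of the $I_k$, with $\omega(x+\tau e_j)=b_j\omega(x)$. Its symmetrization $\sum_{w\in S_N}\operatorname{sgn}(w)^{g}\omega(wx)$ is a nonzero multiple of $\Theta^gF_P$.*

The zeros of the partial Wronskians of the $q_i$ play the role of the nested Bethe roots of [FV, T]. Conjecture 1 of [T] also requires that these roots do not collide. I do not prove that, and Theorem C does not need it. I also make no claim about instanton series.

**Borrowed ideas.** The interlacing integral is modelled on the Jack case [OO, KMS]. Deducing nondegeneracy from self-adjointness follows [MTV]. The contour argument in §6 is in the spirit of [CE].

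## 2. Algebraic preliminaries

Put $\kappa=1-g$. Let $s_1,\dots,s_n$ be commuting variables with $s_i^2=0$. Functions of $x+s$ are defined by Taylor expansion, and $[s]$ denotes the coefficient of $s_1\cdots s_n$. Set
$$U(x,s)=\prod_{i<j}\big(1-g\kappa\,s_is_jV(x_i-x_j)\big).$$
This is unchanged when any $x_i$ is shifted by a multiple of $s_i$. For $n=N$ and any power series $\varphi$, definition (1) says
$$[s]\,\varphi(\langle s\rangle)\,U(x,s)\,\psi(x+s)=\sum_{k=0}^N\varphi^{(k)}(0)\,I_{N-k}\psi(x).\tag{8}$$

If $\Xi(x)=\Theta(x)\prod_ih_i(x_i)$, then
$$\log\Xi(x+s)=\log\Xi+\sum_i s_i\partial_i\log\Xi+\sum_{i<j}s_is_jV(x_i-x_j).$$
Since $a^2-a=-g\kappa$ for $a\in\{g,\kappa\}$, it follows that
$$U(x,s)\,\Xi(x+s)^a=\Xi(x)^{a-1}\,\Xi(x+as)\qquad(a=g,\kappa).\tag{9}$$
In particular we recover Hasegawa's formula [Ha]:
$$\Theta(x)\,D_{N-k}F(x)=[s]\,\frac{\langle s\rangle^k}{k!}\,\Theta(x+gs)\,F(x+s).\tag{10}$$
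For symmetric $F$ the right side is antisymmetric, so $D_k$ preserves $\mathcal A$.

**Lemma 1.** *For generic $x,y\in\mathbb C^n$ and every $\varphi$,*
$$[s]\,\varphi(\langle s\rangle)\,U(x,s)\,C(x+s,y)^\kappa=[s]\,\varphi(\langle s\rangle)\,U(y,s)\,C(x,y-s)^\kappa,\tag{11}$$
$$[s]\,\theta\big(\langle x\rangle-\langle y\rangle+\kappa\langle s\rangle\big)\,U(x,s)\,C(x+s,y)^\kappa=0.\tag{12}$$

Identity (11) is the known kernel identity [R].

*Proof.* Let $\phi_z(t)=\theta(z+t)/(\theta(z)\theta(t))$ and $d=\langle x\rangle-\langle y\rangle$. Frobenius' determinant formula is
$$\theta(z+d)\,C(x,y)=\pm\theta(z)\det[\phi_z(x_i-y_j)].$$
By linearity in the rows,
$$[s]\,e^{\mu\langle s\rangle}\theta(z+d+\kappa\langle s\rangle)\,C(x+\kappa s,y)=\pm\theta(z)\det\big[(\mu\phi_z+\kappa\phi_z')(x_i-y_j)\big].$$
By linearity in the columns, the same holds with $C(x,y-\kappa s)$ on the left. For generic $z$, the functions $e^{\mu v}\theta(z+d+\kappa v)$ span all power series modulo $v^{n+1}$. Together with (9), this gives (11).

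For (12), take $\mu=0$ and let $z\to0$. The right side tends to zero, because $\phi_z'$ is regular at $z=0$. ∎

We also need the operators (2) in a second gauge:
$$\theta^{a-1}M_k^a(\theta^{-a}\chi)=\partial_s^k\left[\frac{\theta(t-as)}{\theta(t)}\Big(\frac{\theta(t-s)}{\theta(t)}\Big)^{-a}\chi(t-s)\right]_{s=0}.\tag{13}$$
The logarithm of the prefactor has no term linear in $s$, and its other Taylor coefficients are multiples of $V,V',\dots$. So (13) is an operator with elliptic coefficients and leading term $(-\partial)^k$.

## 3. Local solutions

**Lemma 2.** *Let $F$ be a $P$-solution, holomorphic near $b$ and invariant under the stabilizer $W\subset S_N$ of $b$. Then $F=0$ in each of these cases:*

*(a) $b=(c,\dots,c)$ and $F(b)=0$;*

*(b) $b=(t_0,0,\dots,0)$ with $\theta(t_0)\ne0$, and $\partial_1^jF(b)=0$ for $0\le j<N$.*

*Proof.* Put $x=b+\epsilon\xi$. By (10), $\epsilon^kD_k$ tends to an operator $D_k^0$ as $\epsilon\to0$. It is given by (10) with $\Theta$ replaced by $\prod_{i<j,\,b_i=b_j}(\xi_i-\xi_j)$. Consider the Dunkl operators
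$$T_i=\partial_i+g\sum_{j\ne i,\ b_j=b_i}\frac{1-(ij)}{\xi_i-\xi_j}.$$
They commute, and $\bar h(T)h>0$ for every nonzero homogeneous polynomial $h$ [D].

On $W$-invariants, $D_k^0=\mathsf e_k(T)$, where $\mathsf e_k$ is the elementary symmetric polynomial. For $k=1,2$ this is a direct computation. In general, both sides have principal symbol $\mathsf e_k$, are homogeneous of degree $-k$, and commute with $(D_1^0)^2-2D_2^0=\sum\partial_i^2+\cdots$. The principal symbol $S(\xi,\eta)$ of their difference therefore has negative degree in $\xi$ and satisfies $\eta\cdot\nabla_\xi S=0$. So $S(\xi,\eta)=\lim_{v\to\infty}S(\xi+v\eta,\eta)=0$ for generic $\eta$.

Suppose $F\neq0$, and let $h$ be its lowest homogeneous term at $b$, of degree $d$. Then $\mathsf e_k(T)h=0$ for all $k\ge1$. By positivity, $\bar h$ is not in the ideal generated by $\mathsf e_1,\dots,\mathsf e_N$.

In case (a) this forces $d=0$. In case (b), the $W$-invariants are spanned modulo that ideal by $1,\xi_1,\dots,\xi_1^{N-1}$, and $T_1=\partial_1$. So $d<N$ and $\partial_1^dh\ne0$. Both conclusions contradict the hypothesis. ∎

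**Lemma 3.** *Let $F$ be a $P$-solution, holomorphic near $(t_0,0,\dots,0)$ with $\theta(t_0)\neq0$, and symmetric in $x_2,\dots,x_N$. Then*
$$L_P^\kappa\big(\theta(t)^{Ng-1}F(t,0,\dots,0)\big)=0.$$

*Proof.* Write $x=(t,y)$, $s=(r,s')$, $T=t-\langle s'\rangle$ and $w=y+gs'$. Multiply (10) by $\theta(t)^{-N\kappa}$, apply $M_k^\kappa$ in $t$, and sum over $k$. Since
$$\sum_k\frac{\langle s\rangle^k}{k!}M_k^\kappa u=\theta(t-\kappa\langle s\rangle)\,u(t-\langle s\rangle),$$
we obtain
$$\Theta(y)\,h(t,y)=[s]\,\theta\big(T-\kappa r+\langle w\rangle-\langle y\rangle\big)\,\theta(T-r)^{-N\kappa}\,\Theta(w)\prod_j\theta(T-\kappa r-w_j)\;F(T,y+s').$$
Here $h=L_P^\kappa\big(\theta(t)^{-N\kappa}\prod_j\theta(t-y_j)\,F\big)$. We must show $h(t,0)=0$.

Work modulo the ideal $J$ of holomorphic germs generated by the symmetric polynomials in $y$ without constant term. Recall that $y_j^{N-1}\in J$ and $\Delta(y)\notin J$. The left side is congruent to $\Delta(y)h(t,0)$.

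Since $r^2=0$, we have $\theta(T-r)^{-N\kappa}=\theta(T)^{Ng}\theta(T-\kappa r)^{-N}$. So the right side is congruent to
$$-\kappa\,[s']\,\theta(T)^{Ng}\,\partial_TA(T,w)\,F(T,y+s'),\qquad A(T,w)=\frac{\theta(T+\langle w\rangle)\,\Theta(T,w)}{\theta(T)^N}.$$

By the Frobenius–Stickelberger formula, $A$ is a constant times $\prod_j\theta(w_j)^N$ times the determinant with rows $(1,V,V',\dots,V^{(N-2)})$, evaluated at $T,w_1,\dots,w_{N-1}$. Expand along the first column. The term from the row of $T$ does not depend on $T$. The term from the row of $w_j$ is $\theta(w_j)^N$ times a holomorphic function.

Hence $\partial_TA$ lies in the ideal generated by the $w_j^N$. But $w_j^N=y_j^N+Ng\,s_j'y_j^{N-1}$ has coefficients in $J$. So $\Delta(y)h(t,0)\in J$, and $h(t,0)=0$. ∎

## 4. Proof of Theorem A

Let $\Omega$ be an open interval of length at most $1$, and let $G(t_1,\dots,t_n)$ be real-analytic on $\Omega^n$. For $x_1<\dots<x_n$ in $\Omega$, define $\Psi_1[G]=G$ and
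$$\Psi_n[G](x)=\int_{y\prec x}|C(x,y)|^\kappa\,\Psi_{n-1}\big[G(\,\cdot\,,\langle x\rangle-\langle y\rangle)\big](y)\,dy.$$
In the next two lemmas, $g$ may be complex with $\operatorname{Re}g>0$.

**Lemma 4.** *The function $|\Theta|^{-g}\Psi_n[G]$ extends to a symmetric real-analytic function on $\Omega^n$. It is jointly analytic in $x$, $g$, $p$ and any analytic parameters of $G$. Its value at $(c,\dots,c)$ is $G(c,\dots,c)\prod_{k=1}^n\Gamma(g)^k/\Gamma(kg)$.*

*Proof.* Use the Dixon–Anderson substitution
$$w_i=\frac{\prod_j(x_i-y_j)}{\prod_{k\ne i}(x_i-x_k)},\qquad \prod_iw_i=\pm\frac{\prod_{i,j}(x_i-y_j)}{\Delta(x)^2},\qquad dw=\pm\frac{\Delta(y)}{\Delta(x)}\,dy.\tag{14}$$
It maps $\{y\prec x\}$ bijectively onto the simplex $w_i>0$, $\sum w_i=1$. The $y_j$ are the roots of the monic polynomial $\sum_iw_i\prod_{k\ne i}(z-x_k)$, and $\langle x\rangle-\langle y\rangle=\sum w_ix_i$. Writing $\widetilde\Psi_n=|\Theta|^{-g}\Psi_n$, we get
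$$\widetilde\Psi_n[G](x)=\int\prod_iw_i^{g-1}\;h(x,y)\;\widetilde\Psi_{n-1}\big[G(\,\cdot\,,\textstyle\sum w_ix_i)\big](y)\,dw.$$
Here $h$ is a product of powers of $\theta(u)/u$, with $u$ running over differences of the variables. It is analytic, symmetric in $x$ and in $y$, and equal to $1$ when all variables coincide.

A symmetric analytic function of the roots of a monic polynomial is analytic in its coefficients. So, by induction, the factor multiplying $\prod w_i^{g-1}$ is analytic in $(x,w)$ on $\Omega^n$ times the closed simplex. It is also invariant under simultaneous permutations of $x$ and $w$. The claims follow, the last one from Dirichlet's integral. ∎

The next identity is the central step.

**Lemma 5.** *For $1\le i\le n$ and $x_n-1<c<x_1$, the expression*
$$B_{n,i}(c)[G](x)=[s]\,U(x,s)\prod_j\theta(x_j+s_j-c)^{-\kappa}\ \Psi_n\big[\theta(t_i-c-g\langle s\rangle)\,G(t-\langle s\rangle e_i)\big](x+s)$$
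*vanishes.*

*Proof.* By Lemma 4 it suffices to treat large real $g$. Let $d$ be the distance from $y$ to the boundary of the box $\{y\prec x\}$. Then $|C(x,y)|^{-1}=O(d)$. Where two $y_j$ approach the same $x_k$, this follows from $ab/(a+b)\le\min(a,b)$. Each derivative costs at most $d^{-1}$, and each factor $V$ at most $d^{-2}$. So for large $g$ we may differentiate under the integral and integrate by parts without boundary terms.

Put $\hat y=(y,c)$, so that $C(x,\hat y)=C(x,y)\prod_j\theta(y_j-c)/\prod_j\theta(x_j-c)$. Then
$$B_{n,i}=\int_{y\prec x}[s]\,U(x,s)\,|C(x+s,\hat y)|^\kappa\,\Phi(y,\langle s\rangle)\,dy,$$
where
$$\Phi(y,v)=\prod_j\theta(y_j-c)^{-\kappa}\ \Psi_{n-1}\Big[\theta(t_i-c-gv)\,G(t-ve_i)\big|_{t_n=\langle x\rangle-\langle y\rangle+v}\Big](y).$$
For $n=1$ the tuple $y$ is empty and there is no integral.

If $i=n$, then $\Phi$ depends on $v$ only through the factor $\theta(\langle x\rangle-\langle\hat y\rangle+\kappa v)$. The integrand vanishes by (12).

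For $i<n$ we use induction on $n$. Write $s=(s',r)$. Apply (11), and then replace $y$ by $y+s'$ in the integrand. This replacement adds only total derivatives. We get
$$B_{n,i}=\int_{y\prec x}[r]\,|C(x,(y,c-r))|^\kappa\ [s']\,U(\hat y,s)\,\Phi(y+s',\langle s'\rangle+r)\,dy.$$
Expanding to first order in $r$ shows that
$$U(\hat y,s)\prod_j\theta(y_j+s_j-c)^{-\kappa}=\beta\;U(y,s')\prod_j\theta(y_j+s_j-c-gr)^{-\kappa},$$
where $\beta=1-g\kappa r\sum_j(\theta'/\theta)(y_j-c)$ does not depend on $s'$. Therefore
$$[s']\,U(\hat y,s)\,\Phi(y+s',\langle s'\rangle+r)=\beta\;B_{n-1,i}(c+gr)[\widetilde G](y).$$
Here
$$\widetilde G(t_1,\dots,t_{n-1})=G(t_1,\dots,t_i-r,\dots,t_{n-1},\langle x\rangle-\langle y\rangle+r).$$
Its last argument is free of $s'$, so it is a fixed parameter. By induction, $B_{n-1,i}(c)$ vanishes for all functions and all admissible $c$, hence also after the nilpotent shifts by $r$. ∎

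*Proof of Theorem A.* Take $\Omega=(0,1)$ and put $S[G]=\prod_j\theta(x_j)^{g-1}\Psi_N[G]$. By (8), Lemma 5 with $c=0$ says that for each $i$,
$$\sum_{k=0}^NI_{N-k}\,S[M_k^gG]=0,\qquad\text{with }M_k^g\text{ acting on }t_i.\tag{15}$$

Let $m_{ik}=(M_k^gu_i)(t_i)$ and $G_0=\det(m_{ik})_{1\le i\le N,\ 0\le k<N}$. The cofactor $\mu_{ij}$ of $m_{ij}$ does not depend on $t_i$. Since $L_P^gu_i=0$,
$$\sum_im_{ik}\mu_{ij}=\delta_{jk}G_0\quad(k<N),\qquad \sum_im_{iN}\mu_{ij}=-P_{N-j}G_0.$$
Apply (15) to $G=u_i(t_i)\mu_{ij}$ and sum over $i$. The result is
$$I_{N-j}S[G_0]=P_{N-j}S[G_0]\qquad(0\le j<N).$$

By Lemma 4, $F=|\Theta|^{-g}S[G_0]$ is a symmetric analytic $P$-solution on $(0,1)^N$. It is nonzero at $(c,\dots,c)$, because
$$G_0(c,\dots,c)=\pm\theta(c)^N\operatorname{Wr}(u_1,\dots,u_N)(c).$$
The equation $D_1F=P_1F$ extends $F$ along the direction $(1,\dots,1)$ to all of $\mathcal U$, with $F(0)\ne0$. Put $F_P=F/F(0)$.

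Uniqueness is Lemma 2(a), and (4) is Lemma 3. Analytic dependence follows by fixing the initial data of the $u_i$ at $t=\frac12$. ∎

## 5. Proof of Theorem B

### 5.1 An analytic eigenbasis

For $F,G\in\mathcal A$,
$$\int (D_kF)\,G\,|\Theta|^{2g}=(-1)^k\int F\,(D_kG)\,|\Theta|^{2g}.$$
This follows from (1) by integration by parts for large $g$, and then for $\operatorname{Re}g>0$ by analytic continuation, as in [KT]. So the operators $\mathrm i^kD_k$ are symmetric on $\mathcal A$.

A subscript $0$ will mean $p=0$. The map $F\mapsto(\Theta/\Theta_0)^gF$ is a unitary map $\mathcal H\to\mathcal H_0$ preserving $\mathcal A$. It turns the Hamiltonian into $H_0+W_p$, where
$$W_p=g(g-1)\sum_{i<j}(V-V_0)(x_i-x_j)\in\mathcal A.$$

We use these standard facts [Mac, Ch. VI]. The Jack Laurent polynomials $J_\lambda$ form an orthogonal basis of $\mathcal H_0$. They are triangular in the monomial basis for the dominance order. They are joint eigenfunctions at $p=0$, with the polynomials $P^\lambda(0)$ of Theorem B. In particular $H_0J_\lambda=2\pi^2\|\lambda+g\rho\|^2J_\lambda$.

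It follows that $H_0+W_p$ is self-adjoint with compact resolvent. By symmetry, its domain contains $\mathcal A$.

**Lemma 6.** *Let $p$ range over a compact subset of $(-1,1)$, and $E$ over a bounded set. The normalized eigenfunctions of $H_0+W_p$ with eigenvalue $E$ extend holomorphically, with a uniform bound, to a fixed complex neighbourhood of $\mathbb R^N/\mathbb Z^N$.*

*Proof.* Let $\Pi_n$ be the projection onto the span of the $J_\lambda$ with $\max|\lambda_j|=n$. On this span $H_0\ge2\pi^2n^2$. The range of $\Pi_0+\dots+\Pi_n$ consists of the symmetric trigonometric polynomials of degree at most $n$ in each variable. Truncating the Fourier series of $W_p$ therefore gives $\|\Pi_nW_p\Pi_m\|\le K e^{-\delta|n-m|}$, with uniform $K,\delta>0$.

For a normalized eigenfunction $F$, the numbers $a_n=\|\Pi_nF\|\le1$ satisfy
$$(2\pi^2n^2-E)\,a_n\le K\sum_me^{-\delta|n-m|}a_m.$$
Let $A_R=\sup_ne^{\delta\min(n,R)/2}a_n$. There is $n_0$, independent of $R$, such that each term with $n\ge n_0$ is at most $A_R/2$. So $A_R\le e^{\delta n_0/2}$, and $a_n$ decays exponentially.

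By Bernstein's inequality, a trigonometric polynomial $h$ of degree at most $n$ has $|h|\ge\frac12\sup|h|$ on a ball of radius comparable to $1/(n+1)$. Hence $\sup|h|$ is at most a fixed polynomial in $n$ times $\|h\|$. Also $|h(x)|\le e^{2\pi n\sum|\operatorname{Im}x_j|}\sup_{\mathbb R^N}|h|$. So $\sum\Pi_nF$ converges uniformly on a fixed strip. ∎

Each eigenspace of the Hamiltonian is thus a finite-dimensional subspace of $\mathcal A$. The commuting symmetric operators $\mathrm i^kD_k$ preserve it. So $\mathcal H$ has an orthogonal basis of joint eigenfunctions in $\mathcal A$, and $\mathrm i^kP_k$ is real for $P\in\Sigma_p$. By Lemma 2(a), every $P$-solution in $\mathcal A$ is a multiple of $F_P$.

### 5.2 The quantization condition

**Lemma 7.** *Let $F$ be symmetric and real-analytic on $\mathcal U$, with $F(x+e_1)=F(x)$ on $\mathcal U\cap(\mathcal U-e_1)$. Then $F$ extends to an element of $\mathcal A$.*

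*Proof.* The integer translates of $\mathcal U$ cover $\mathbb R^N$. So it suffices to show $F(x+m)=F(x)$ whenever $m\in\mathbb Z^N$ and $x,x+m\in\mathcal U$. By symmetry and continuity, assume $x_1<\dots<x_N$.

All the points $x+e_1+\dots+e_k$ lie in $\mathcal U$, so $F$ has the same value at each. In particular $F$ is invariant under translation by $(1,\dots,1)$. Finally, $m_i-m_j\in\{0,1\}$ for $i<j$. So $m$ equals some $e_1+\dots+e_k$ modulo $(1,\dots,1)$. ∎

*Part 1.* If $P\in\Sigma_p$, then $f_P$ is periodic and (5) holds. Conversely, assume (5). The function $F_P(x+e_1)-F_P(x)$ is a $P$-solution on the convex set $\mathcal U\cap(\mathcal U-e_1)$, symmetric in $x_2,\dots,x_N$. It vanishes by Lemma 2(b) at $(-\frac12,0,\dots,0)$. Lemma 7 gives $P\in\Sigma_p$. The rest was proved in §5.1.

*Part 2.* Reality was proved in §5.1. Let $v$ lie in the kernel of the Jacobian of (5) at a solution $P$. Let $\dot F$ be the derivative of $F_P$ in the direction $v$. Then
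$$(D_k-P_k)\dot F=v_kF_P.$$
So $\dot F(x+e_1)-\dot F(x)$ is a $P$-solution, and it vanishes by Lemma 2(b). By Lemma 7, $\dot F\in\mathcal A$. Symmetry now gives $v_k\|F_P\|^2=((D_k-P_k)\dot F,F_P)=0$. Hence $v=0$.

*Part 3.* By part 2 and the implicit function theorem, each spectral point lies on a unique local analytic branch $P(p)$. Suppose a maximal branch has an endpoint $p_*\in(-1,1)$. Its energy satisfies $|E'(p)|\le\sup|\partial_pW_p|$ by the Hellmann–Feynman formula, so it stays bounded near $p_*$.

By Lemma 6 and Montel's theorem, the normalized eigenfunctions converge along some sequence $p_n\to p_*$ to a nonzero $F\in\mathcal A$. Evaluating the eigenvalue equations at a point where $\Theta F\neq0$ shows that $P(p_n)$ converges to some $P_*\in\Sigma_{p_*}$. The local branch through $P_*$ then extends ours, a contradiction.

So every branch is defined on $(-1,1)$, and distinct branches are disjoint. Their values at $p=0$ give the labelling.

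*Part 4.* Consider the solutions $\chi$ on $(0,1)$. Let $A_+$ and $A_-$ be continuation from $t$ to $t+1$, passing above and below the point $1$ respectively. By (13) the equation has elliptic coefficients, so translation by $\tau$ conjugates $A_+$ to $A_-$.

The solution $\chi_0=\theta^{(N-1)g}f_P$ satisfies $A_\pm\chi_0=\alpha^{\pm1}\chi_0$, where $\alpha=e^{-\pi\mathrm i(N-1)g}$.

Suppose $g$ is irrational. The equation $L_P^{\kappa}q=0$ then has $N-1$ independent holomorphic solutions at $t=1$, since the first $N-1$ Taylor coefficients are free. They give a complement to $\mathbb C\chi_0$ on which $A_+=\mu A_-$, where $\mu=e^{2\pi\mathrm ig}$. Taking traces on the quotient by $\mathbb C\chi_0$,
$$\operatorname{tr}A_+^m-\alpha^m=\mu^m\big(\operatorname{tr}A_+^m-\alpha^{-m}\big).$$
Thus $\operatorname{tr}A_+^m=\sum_{j=0}^{N-1}(\alpha\mu^j)^m$ for all $m\ge1$, which is the claim. By part 2, any spectral point continues to nearby $g$. So rational $g$ follow by continuity. ∎

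## 6. Proof of Theorem C

Here $g=l+1$ and $\tau\in\mathrm i\mathbb R_{>0}$. We use one result of [CEO, §3]: every local joint eigenfunction of the $I_k$ extends meromorphically to $\mathbb C^N$, with poles only on the hyperplanes $x_i-x_j\in\Lambda$.

Near a generic point of $x_i=x_j$, use the coordinates $r=x_i-x_j$, $(x_i+x_j)/2$ and the remaining $x_k$. The even and odd parts in $r$ of a meromorphic eigenfunction of $H$ are again eigenfunctions. Their leading exponents $\nu$ satisfy $\nu(\nu-1)=l(l+1)$. So every meromorphic eigenfunction has the form
$$r^{-l}\alpha+r^{l+1}\beta,\qquad\alpha,\beta\text{ holomorphic and even in }r.\tag{16}$$
In particular, an eigenfunction of parity $(-1)^g$ is divisible by $r^g$. Also, a product of two eigenfunctions has no $r^{-1}$ term.

**Step 1: a Wronskian count.** Let $\mathcal Q$ be a $d$-dimensional space of entire functions such that $\theta^{-l}\mathcal Q$ is invariant under translations by $\Lambda$. The Wronskian of $\theta^{-l}\mathcal Q$ has constant multipliers, so it has equally many zeros and poles modulo $\Lambda$. Hence $\operatorname{Wr}\mathcal Q$ has exactly $dl$ zeros modulo $\Lambda$.

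If $\mathcal Q$ contains a function of order $Ng-1$ at $0$, then $\operatorname{Wr}\mathcal Q$ vanishes there to order at least $Ng-d$. So $d\ge N$. If $d=N$, all its zeros lie in $\Lambda$, and they have order $Nl$.

**Step 2: translates of an eigenstate.** Let $P\in\Sigma_p$ and $\psi=\Theta^gF_P$. Put $B\phi(x)=\phi(x+\tau e_1)$, and let $\mathcal E$ be the span of the $B^m\psi$, $m\in\mathbb Z$.

Every $\phi\in\mathcal E$ satisfies $\phi(x+e_j)=\varepsilon\phi(x)$, where $\varepsilon=(-1)^{(N-1)g}$. It has parity $(-1)^g$ under transpositions of $x_2,\dots,x_N$. By (16), the function $\phi(t,y)\prod_j\theta(t-y_j)^l/\Theta(y)^g$ is holomorphic for all $t$ and small $y$. So
$$\chi_\phi(t)=\big[\phi(t,y)/\Theta(y)^g\big]_{y=0}$$
is meromorphic. By Lemma 3, $\theta^l\chi_\phi\in\ker L_P^{-l}$. This function is entire, because the exponents are nonnegative.

The map $\phi\mapsto\chi_\phi$ is injective by Lemma 2(b), and it turns $B$ into translation by $\tau$. Moreover $\theta^l\chi_\psi=\theta^{Ng-1}f_P$. By Step 1, $\dim\mathcal E=N$.

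**Step 3: $B$ is self-adjoint.** Give $\mathcal E$ the positive definite form
$$(\phi_1,\phi_2)=\int_{[0,1]^N+\frac\tau2e_1}\overline{\phi_1}\,\phi_2\,dx.$$
On this contour, $\overline{\phi_1}$ equals $\phi_1^*(x)=\overline{\phi_1(\bar x+\tau e_1)}$, which is a meromorphic eigenfunction of $H$. We have $(B\phi_1)^*=B^{-1}\phi_1^*$. Thus $(\phi_1,B\phi_2)$ and $(B\phi_1,\phi_2)$ are the integrals of the $\mathbb Z^N$-periodic function $h=\phi_1^*\,B\phi_2$ over the two contours $[0,1]^N\pm\frac\tau2e_1$.

The function $h$ has no poles on $x_i-x_j\in\mathbb Z$ for $i,j\ge2$. So we may move $x_2,\dots,x_N$ to distinct horizontal lines near $\mathbb R$. The difference of the two integrals is then a sum over $j\geq2$ of integrals of
$$\oint dr\int h\big|_{x_1=x_j+r}\,dx_j,$$
where $r$ runs over a small circle and $x_j$ over a period. By periodicity and Cauchy's theorem, we may replace $x_j$ by $x_j-r/2$ in the inner integral. The residue in $r$ then vanishes by (16).

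So $B$ is self-adjoint. It has the cyclic vector $\psi$, so it has $N$ distinct real eigenvalues $b_i$. The eigencomponents $\phi_i$ of $\psi$ are all nonzero.

Put $q_i=\theta^l\chi_{\phi_i}$. Then $q_i$ is entire, and $q_i/\theta^l$ has multipliers $\varepsilon$ and $b_i$. So $q_i$ has $l$ zeros $a_{ik}$ modulo $\Lambda$. The quotient $q_i/\prod_k\theta(t-a_{ik})$ has an entire elliptic logarithmic derivative, so it equals $c_ie^{2\pi\mathrm i\xi_it}$, with $e^{2\pi\mathrm i\xi_i}=\varepsilon$. Finally $\sum q_i=\theta^{Ng-1}f_P$. Hence the $q_i$ form a Bethe solution spanning $\ker L_P^{-l}$.

**Step 4: the converse.** Given a Bethe solution, let $\mathcal L$ be the monic operator of order $N$ that annihilates the $q_i$. Its coefficients are $N\times N$ minors of $(q_i^{(j)})_{0\le j\le N}$ divided by the Wronskian. By (6), each minor vanishes at $0$ to order at least $Ng-1-N=Nl-1$. Together with Step 1, this shows that $\mathcal L$ has two properties:

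* $\theta^{-l}\mathcal L\,\theta^l$ has elliptic coefficients;
* $\theta\mathcal L$ has entire coefficients.

The leading coefficient of any operator with these properties is elliptic with at most one simple pole, hence constant. By (13), each $\theta^{-1}M_k^{-l}$ has these properties. Subtracting multiples of them in turn gives $(-1)^N\theta\mathcal L=L_P^{-l}$ for a unique $P$.

By (4) and (6), $\sum q_i=\theta^{Ng-1}f_P$. Under $t\mapsto t+1$, each $q_i$ is multiplied by $(-1)^l\varepsilon=(-1)^{Ng-1}$. So $f_P$ is periodic, and $P\in\Sigma_p$ by Theorem B.

The $q_i/\theta^l$ are independent eigenvectors of translation by $\tau$. By Step 3 that operator has simple spectrum, so the $q_i$ are the functions constructed there. This proves parts 1 and 2.

**Step 5: the Bethe vector.** The operators $I_k$ are unchanged when $g$ is replaced by $-l$, which replaces $\kappa$ by $l+1$. With these values, the proof of Lemma 5 applies to $R_n$ in place of $\Psi_n$. The box is replaced by a product of small circles, so there are no boundary terms. The cofactor argument following (15) then gives $I_k\omega=P_k\omega$.

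For $x\in\mathbb C^k$ and $y\in\mathbb C^{k-1}$, the function
$$E(x,y)=C(x,y)\,\theta(\langle x\rangle-\langle y\rangle)\prod_j\theta(y_j)\Big/\prod_i\theta(x_i)$$
is elliptic in each variable. Indeed, in each variable it has $k$ zeros and $k$ poles, with equal sums. Formula (7) is the iterated residue of
$$\prod_kE(x^k,x^{k-1})^{l+1}\,\det\big[(\theta^{-l-1}M_{j-1}^{-l}q_i)(t_i)\big].$$
Shifting $x_j^k$ by a period for all $k\ge j$ shifts $t_j$ and no other $t_i$. By (13), $\omega$ therefore has multipliers $\varepsilon$ and $b_j$ in the variable $x_j$.

To see that $\omega\neq0$, put $x=(c,\dots,c)+\epsilon\zeta$. We claim that
$$\lim_{\epsilon\to0}\epsilon^{l\,n(n-1)/2}R_n[G](x)=\pm\,G(c,\dots,c)\,\Delta(\zeta)^{-l}\prod_{k=1}^n\frac{(kl)!}{l!^k}.$$
After rescaling, $\theta(u)$ is replaced by $u$. The substitution (14) then reduces the inductive step to
$$\operatorname*{Res}_{w_1=\dots=w_{n-1}=0}\ \prod_{j<n}w_j^{-l-1}\Big(1-\sum_{j<n}w_j\Big)^{-l-1}=\frac{(nl)!}{l!^n},$$
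which follows from the multinomial theorem. For the determinant in (7), $G(c,\dots,c)=\pm\theta(c)^N\operatorname{Wr}(q_1,\dots,q_N)(c)$. This is nonzero for $c\notin\Lambda$, so $\omega\ne0$.

Since the $b_j$ are distinct, the $N!$ functions $\omega(wx)$ have distinct multipliers and are linearly independent. Their signed sum is therefore nonzero. It has parity $(-1)^g$ under all transpositions, and multiplier $\varepsilon$ under each $e_j$. By (16), its quotient by $\Theta^g$ lies in $\mathcal A$. By Theorem B, that quotient is a multiple of $F_P$. ∎
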